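\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimP}{\dim_{\mathrm P}}

\begin{document}

\title[The pinned Falconer problem]{Pinned distance sets and perpendicular bisectors}
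\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact set $E\subset\R^2$ of Hausdorff dimension greater than $11/9$ contains a point $x$ whose pinned distance set $\{|x-y|:y\in E\}$ has positive Lebesgue measure. The previous threshold, due to Guth, Iosevich, Ou and Wang, was $5/4$. If the dimension exceeds $6/5$, we find a pin whose distance set has Hausdorff dimension $1$. We also enlarge the range of Hausdorff and packing dimensions treated by Gan, Liu and Wu. The proof combines $L^2$ ball inflation with an analysis of the perpendicular bisectors that carry an abnormal amount of mass.
\end{abstract}

\maketitle

\section{Introduction}
Write $\Delta_x(E)=\{|x-y|:y\in E\}$ for the distance set of $E\subset\R^2$ pinned at $x$, and $\dimH$, $\dimP$ for Hausdorff and packing dimension. Our main result is the following.

\begin{theorem}\label{main}
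Let $E\subset\R^2$ be compact, with $\alpha=\dimH E>1$ and $\beta=\dimP E$. Suppose that either
\[\alpha>\frac{11}{9},\]
or
\begin{equation}\label{cond}
\alpha>\frac32-\frac1{2\beta}\quad\text{and}\quad(\beta-1)(6-5\alpha)<(\alpha-1)(4-3\alpha).
\end{equation}
Then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

For full dimension the threshold is lower.

\begin{theorem}\label{dimthm}
If $E\subset\R^2$ is compact and $\dimH E>\frac65$, then $\dimH\Delta_x(E)=1$ for some $x\in E$.
\end{theorem}

Theorem \ref{main} contains the main theorem of Gan, Liu and Wu \cite{GLW}.

\begin{corollary}
The conclusion of Theorem \ref{main} holds if $\alpha>\frac32-\frac1{2\beta}$ and $P:=\alpha^3-(2\beta-1)\alpha^2-2\alpha+3\beta-1<0$.
\end{corollary}
\begin{proof}
We may assume $a:=\alpha-1\le\frac29$. The second inequality in \eqref{cond} says that $(\beta-1)(1-5a)<a(1-3a)$, which is automatic for $a\ge\frac15$. For $a<\frac15$, the hypothesis $P<0$ says that $(\beta-1)(1-4a-2a^2)<a(1-2a-a^2)$. This is stronger, because
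\[(1-3a)(1-4a-2a^2)-(1-5a)(1-2a-a^2)=a^2+a^3>0.\qedhere\]
\end{proof}

\begin{remark}
The pinned Falconer conjecture asserts that $\alpha>1$ suffices in Theorem \ref{main}. We do not prove it. Section \ref{overview} shows where the numbers $\frac{11}9$ and $\frac65$ come from.
\end{remark}

\subsection{Historical results}
Falconer \cite{Fal} conjectured that a compact subset of $\R^d$ of dimension greater than $d/2$ has a distance set of positive measure. In the plane he proved this above $3/2$, and Wolff \cite{Wol} proved it above $4/3$. Liu \cite{Liu19} made Wolff's result pinned, and Guth, Iosevich, Ou and Wang \cite{GIOW} obtained the pinned threshold $5/4$. Liu \cite{Liu26} then settled the case $\dimH E=\dimP E>1$. Gan, Liu and Wu \cite{GLW} went below $5/4$ when $\dimP E<2$.

The unpinned conjecture was recently proved by OpenAI \cite{OAI}; see \cite{ILL,BIY} for other accounts and \cite{Wang} for curved norms. Those arguments average over both endpoints and do not produce a pin. Lower bounds for $\dimH\Delta_x(E)$ appear in \cite{KS,FS,IY}, among others. To our knowledge, $5/4$ was the best threshold for general sets in both Theorem \ref{main} and Theorem \ref{dimthm}.

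Several ideas below are borrowed. Discarding bad directions by means of Orponen's radial projection theorem \cite{Orp} comes from \cite{KS,GIOW}, and the optimization over branching functions comes from \cite{KS}. Sections \ref{structure} and \ref{inflation} adapt the ball inflation of \cite{Liu26,GLW}. Bisectors are a classical tool for the discrete problem \cite{Sze,LSZ}. Proposition \ref{triangles} is a continuous version of the three-point argument of Solymosi and T\'oth \cite{ST}, and Proposition \ref{trapezoids} uses a double count in the manner of Kaufman \cite{Kau}.

\subsection{Structure of the paper}
Section \ref{overview} is an informal overview. Sections \ref{uniform} and \ref{structure} deal with branching functions. Section \ref{reduction} reduces both theorems to Proposition \ref{reduced}, an estimate at a single frequency. We construct the good pairs in Section \ref{goodbad} and count their collisions in Section \ref{good}. Proposition \ref{reduced} is proved in Section \ref{proof}, using a ball inflation estimate that is postponed to Section \ref{inflation}.

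\subsection{Notation}
Throughout, $R$ is a large power of $2$ and $\de=R^{-1}$. The constant in $A\lesssim B$ may depend on the measures and the parameters, but not on $R$. We write $A\lessapprox B$, or $A=O^*(B)$, if $|A|\lesssim R^{C\e}B$ with $C$ depending only on the parameters $a,\ga$ below. The letter $c$ denotes positive constants depending only on $a,\ga$. We let $\cD_t$ be the family of dyadic squares with side in $(R^{-t}/2,R^{-t}]$. We put $e_\theta=(\cos\theta,\sin\theta)$, and $\phi_r(t)=r^{-1}\phi(t/r)$ for a function $\phi$ on $\R$. For a set $G$ of pairs $(x,y)$, we put $G_y=\{x:(x,y)\in G\}$.

\section{An overview of the proof}\label{overview}
\subsection{A model case}
This subsection is heuristic and is not used later. Let the points $x$ and the pins $y$ each consist of $R^{1+a}$ evenly spread $\de$-balls. A $\de$-annulus about a pin should contain $R^a$ points, with neighbours at distance $\rho=R^{-a}$. Two such neighbours \emph{collide}, that is, have the same distance to $y$ up to $\de$, when $y$ is within $w=\de/\rho$ of their bisector. Call a strip of width $w$ irregular if its number of pins is not close to the expected one. An $L^2$ estimate shows that a proportion at most about $R^{-2a}$ of strips is irregular. So among the $R^{1-2a}$ strips through a typical pin with directions in a given $\rho$-arc, the irregular ones form a set $B$ of at most $R^{1-4a}$ directions. If $a>\frac14$ there are none.

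\subsection{Triangles}
If points on a circle about $y$ have polar angles $\theta,\theta'$, their bisector has direction $(\theta+\theta')/2$. If three points have pairwise irregular bisectors, their angles therefore lie in $B+B-B$. This is a negligible set when $3(1-4a)<1-2a$, that is, when $a>\frac15$. Then at least a third of the colliding pairs are regular, which gives Theorem \ref{dimthm}.

\subsection{Trapezoids}
Positive measure requires almost all colliding pairs to be regular. If many are irregular, then many pairs $x,x''$ have a common irregular neighbour, so that $(\theta-\theta'')/2\in B-B$. A $w$-tube through $y$ meets $R^a$ different $\rho$-squares of the set. If $2(1-4a)<a$, that is, $a>\frac29$, then two distant points of one tube have their partners in one tube as well. These four points form an isosceles trapezoid whose legs meet at $y$, so they nearly determine $y$. There are not enough trapezoids to account for all the pins.

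For general sets, ball inflation either finishes the proof directly or stops at a scale where the pins resemble those of the model.

\subsection{Parameters}
The numbers $a,\ga$ are fixed in Section \ref{reduction}. We then choose
\[\e\ll\eta\ll\ka\ll\zeta\ll\ga,\]
each small in terms of the larger ones and of the fixed data. We take $1/\e$ to be an even integer and call the points of $\e\Z$ \emph{grid points}.

\section{Uniform measures and branching functions}\label{uniform}
We subtract the critical exponent $1$ from the usual branching function.

\begin{definition}
Let $f:[0,1]\to\R$ be $1$-Lipschitz and linear between grid points. A measure $m$ of mass at most $1$ is \emph{uniform with branching function} $f$ if, for all $x$ and all $t\in[0,1]$,
\[m(B(x,R^{-t}))\lessapprox R^{-t-f(t)},\qquad\#\{Q\in\cD_t:m(Q)>0\}\lessapprox R^{t+f(t)}.\]
\end{definition}

For such a measure, a dyadic decomposition gives
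\begin{equation}\label{energy}
\iint_{|x-x'|\lesssim R^{-u}}\frac{dm(x)\,dm(x')}{|x-x'|+R^{-v}}\lessapprox R^{-\min_{[u,v]}f},\qquad0\le u\le v\le1.
\end{equation}

\begin{lemma}\label{pieces}
Let $m$ be a probability measure on $[0,1)^2$ with $m(B(x,r))\lesssim r^\alpha$. After removing a set of mass $\lesssim R^{-\e}$, one can split $[0,1)^2$ into $O_\e(1)$ Borel sets, on each of which $m$ is uniform with a branching function $f(t)\ge(\alpha-1)t-3\e$. If $\supp m$ is covered by $O(r^{-\beta})$ balls of radius $r$ for every $r\le1$, one can also arrange that $f(t)\le(\beta-1)t+\e$.
\end{lemma}
\begin{proof}
For a grid point $t$, let $R^{-k_x(t)}$ be the mass of the square of $\cD_t$ containing $x$. Remove the $x$ for which $k_x(t')>k_x(t)+2(t'-t)+\e$ for some grid points $t<t'$. Their mass is $\lesssim R^{-\e}$, since a square of $\cD_t$ contains $O(R^{2(t'-t)})$ squares of $\cD_{t'}$. Under the covering hypothesis, also remove the $x$ for which $k_x(t)>\beta t+\e$ for some $t$; their mass obeys the same bound.

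Let $F_x(t')$ be the largest grid point not exceeding $\min_{t\le t'}(k_x(t)+2(t'-t))$. Then $k_x-2\e\le F_x\le k_x$, and consecutive increments of $F_x$ lie in $[0,2\e]$. Group the points according to $F_x$, and let $f$ interpolate $F_x(t)-t$.
\end{proof}

\section{A structure lemma for Lipschitz functions}\label{structure}
Let $g$ be a branching function and put $H(s)=g(1-s)$. A \emph{step} is a pair of grid points $s<s'\le2s$ with $s<\frac12$. Its \emph{cost} is $H(s')-\min_{[s,s']}H$.

\begin{lemma}\label{chain}
Let $0<a<\frac14$, suppose that $g(1)\ge a$, and let $s_0\in(0,a)$ be a grid point. There is a chain of $O(\log(1/s_0))$ steps from $s_0$ to a point $b\ge a$, of total cost at most $a+\e$, such that either $b\ge\frac12$ or
\begin{equation}\label{stuck}
g(v)\ge\begin{cases}3a-b,&1-2b\le v\le1-b,\\ v-1+3a+b,&0\le v\le1-2b.\end{cases}
\end{equation}
Suppose in addition that $at-3\e\le g(t)\le(\beta-1)t+\e$ on $[0,1]$, where
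\begin{equation}\label{pack}
(\beta-1)(1-2a)<2a,\qquad(\beta-1)(1-5a)<a(1-3a).
\end{equation}
Then $b\ge\frac12$, provided that $\e$ is small in terms of $a,\beta$.
\end{lemma}
\begin{proof}
The function $W(s)=s+H(s)$ is nondecreasing and $2$-Lipschitz. Since $H$ is $1$-Lipschitz, a step costs at most $(W(s')-W(s))/2$. Let $s_1$ be the first positive grid point with $W(s_1)\ge W(0)+2a$ or $s_1=\frac12$. Then $s_1\ge a$. Doubling repeatedly, with a shorter last step, we reach $s_1$ at total cost at most $a+\e$.

From a point $s<\frac12$, now move to the largest minimizer of $H$ on $[s,2s]$. This costs nothing, and two consecutive moves more than double $s$. Let $b$ be the point where we reach $[\frac12,1]$ or stop moving. If $b<\frac12$, then $H\ge H(b)$ on $[b,2b]$, and $b+H(b)\ge W(s_1)\ge3a$. This is the first line of \eqref{stuck}. The second follows from the Lipschitz condition.

Under the additional hypothesis, $b<\frac12$ and $H(b)\le H(2b)$ would give
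\[\max\{3a-b,\ a(1-b)\}-(\beta-1)(1-2b)\le4\e.\]
The left side is piecewise linear in $b$, with a single corner at $2a/(1-a)$. By \eqref{pack} it is positive at $b=a$ and at the corner. It is also positive at $b=\frac12$. Hence it is positive on $[a,\frac12]$, a contradiction for small $\e$.
\end{proof}

\section{Reduction to a single frequency}\label{reduction}
Let $0<a<\frac14$ and $0<\ga<a$. Let $\mu$ and $\nu$ be probability measures supported in the discs of radius $10^{-3}$ about $(\frac34,\frac12)$ and $(\frac14,\frac12)$ respectively, with
\begin{equation}\label{frost}
\mu(B(x,r))+\nu(B(x,r))\lesssim r^{1+a+5\ga}.
\end{equation}
Put $d_y(x)=|x-y|^2$, and let $\theta(x,y)\in(-\frac1{100},\frac1{100})$ be the argument of $x-y$. Let $P_{\le R}$ be a standard smooth even frequency cutoff on $\R$, equal to $1$ on $[-R,R]$ and supported in $[-2R,2R]$. Put $P_R=P_{\le R}-P_{\le R/2}$.

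\begin{proposition}\label{reduced}
\begin{enumerate}[label=(\roman*)]
\item Suppose that $a>\frac29$, or that \eqref{pack} holds and $\supp\nu$ is covered by $O(r^{-\beta})$ balls of radius $r$ for every $r\le1$. Then, for some $c_0>0$,
\[\int\|P_R(d_y)_*\mu\|_{L^1}\,d\nu(y)\lesssim R^{-c_0}.\]
\item Suppose that $a>\frac15$ and $\tau>0$. Then, for some $c_0>0$,
\[\int\sup_\chi\Big|\int\chi\cdot P_R(d_y)_*\mu\Big|\,d\nu(y)\lesssim R^{-c_0}.\]
The supremum is over all $\chi$ with $|\chi|\le1$ such that $|\chi|$ has average at most $R^{-\tau}$ on every interval of length $R^{\ga-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
If $\alpha>\frac{11}9$, choose $a\in(\frac29,\frac14)$ with $a<\alpha-1$. Otherwise, \eqref{cond} is \eqref{pack} with $a=\alpha-1$, and it persists when we decrease $a$ and increase $\beta$ slightly. Take $\ga$ with $1+a+5\ga<\alpha$. Restrict a Frostman measure on $E$ to two small discs, normalize, and apply a similarity. This gives $\mu,\nu$ as above.

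In the second case, recall that packing dimension equals modified upper box dimension. So we may restrict $\nu$ further, to a closed set of positive mass with upper box dimension less than the new $\beta$.

Summing (i) over $R$ shows that $(d_y)_*\mu$ is absolutely continuous for $\nu$-almost every $y$. For such $y$ we have $|\Delta_y(E)|>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimthm}]
Choose $\mu,\nu$ in the same way, with $a>\frac15$, and fix $0<\tau<1$. Call a union $Z\subset[0,1)$ of dyadic $r$-intervals \emph{sparse} if every dyadic interval $I$ with $|I|\ge r$ contains at most $(|I|/r)^{1-\tau}$ of them.

Let $\varphi\ge1_{[-1,1]}$ be a Schwartz function with spectrum in $[-1,1]$, and put $\chi=\varphi_r*1_Z$. Then $1_Z\le\chi\lesssim1$, and $\chi$ has average $\lesssim(r/l)^\tau$ on intervals of length $l\in[r,1]$. For a dyadic $R_0\sim r^{-1/2}$, write
\[\chi=P_{\le R_0}\chi+\sum_{R_0<R\le1/r}P_R\chi.\]
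The first term is $O(r^{\tau/2})$ pointwise. To the others we apply (ii), with $\ga\tau$ in place of $\tau$. Thus $\int\max_Z(d_y)_*\mu(Z)\,d\nu(y)\lesssim r^{c_1}$ for some $c_1>0$, the maximum being over sparse sets at scale $r$. For $\nu$-almost every $y$ these maxima are therefore summable over dyadic $r$.

Suppose that $\dimH d_y(\supp\mu)<1-\tau$ for such a $y$. Given $r_0>0$, cover this compact set by finitely many disjoint dyadic intervals with $\sum|I|^{1-\tau}\le r_0^{1-\tau}$. Whenever the intervals inside a dyadic interval $I'$ contribute more than $|I'|^{1-\tau}$ to the sum, replace them by $I'$. When this process ends, all lengths are at most $r_0$, and the intervals of each length form a sparse set. So the total mass of $(d_y)_*\mu$ is bounded by a tail of a convergent series, which is absurd for small $r_0$. Finally, let $\tau\to0$ along a sequence.
\end{proof}

Fix an even smooth function $\phi\ge0$ of integral $1$, supported in $[-\frac12,\frac12]$. Put
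\[K=\phi*\phi,\qquad\psi=\sum_{j=0}^N(-1)^j\binom Nj\phi(\cdot-j),\qquad N=100/\e.\]
Then $K(0)>0$ and $0\le\widehat K\le1$, and the moments of $\psi$ of order less than $N$ vanish. Since $\widehat\psi(\xi)=(1-e^{-i\xi})^N\widehat\phi(\xi)\ne0$ for $\frac12\le|\xi|\le2$, the operator $P_R$ is convolution with $k_\de*\psi_\de$ for some Schwartz function $k$. It therefore suffices to prove Proposition \ref{reduced} with $P_R(d_y)_*\mu$ replaced by $u(\mu,y)$, where
\[u(m,y)=\psi_\de*(d_y)_*m.\]
Note that $\|u(m,y)\|_1\lesssim m(\R^2)$.

By Lemma \ref{pieces}, we may replace $\mu$ and $\nu$ by uniform restrictions, which we do not normalize. \emph{From now on $\mu,\nu$ denote these restrictions, and $f,g$ are their branching functions.} In particular,
\begin{equation}\label{floor}
f(1),\,g(1)\ge a+4\ga,\qquad g(v)\ge av-3\e.
\end{equation}
Apply Lemma \ref{chain} to $g$, with $s_0\in[\ga/4,\ga/2]$. In every case of Proposition \ref{reduced},
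\begin{equation}\label{alt}
\text{either }b\ge\tfrac12,\quad\text{or }a>\tfrac15\text{ and \eqref{stuck} holds}.
\end{equation}
In part (i), the second alternative only needs to be considered when $a>\frac29$.

\section{The good-bad decomposition}\label{goodbad}
\subsection{Typical directions}
We use Orponen's theorem \cite{Orp} in the form given in \cite[Theorem 3.7]{GIOW}. For two separated measures satisfying \eqref{frost}, there is $p>1$, depending only on the exponent, such that the law of $\theta(\cdot,y)$ under the first has a density whose $L^p$ norm lies in $L^p$ of the second. By H\"older's inequality, for every Borel set $Z\subset\R^2\times[-1,1]$,
\begin{equation}\label{orp}
(\mu\times\nu)\{(x,y):(y,\theta(x,y))\in Z\}\lesssim\big((\nu\times d\theta)(Z)\big)^c.
\end{equation}
The same holds for the condition $(x,\theta(x,y))\in Z$, with $\mu\times d\theta$ on the right. Both inequalities survive the restriction to uniform pieces.

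\begin{lemma}\label{rect}
Fix $C\ge1$, $\ka'>0$ and $0\le u\le v\le1$. Outside a set of pairs $(x,y)$ of measure $\lesssim R^{-c\ka'}$, the $CR^{-u}\times CR^{-v}$ rectangle centred at $y$, with long side in direction $\theta(x,y)$, has $\nu$-mass $\lessapprox R^{\ka'-v-\min_{[u,v]}g}$. The same holds for $\mu$ and $f$, with rectangles centred at $x$ and long side parallel or perpendicular to $x-y$.
\end{lemma}
\begin{proof}
A point $y'$ with $|y-y'|\lesssim R^{-u}$ lies in the rectangle at $y$ for a set of directions of measure $\lesssim R^{-v}/(|y-y'|+R^{-v})$. By \eqref{energy}, the mass of the rectangle has $\nu\times d\theta$-integral $\lessapprox R^{-v-\min_{[u,v]}g}$. Apply Markov's inequality and \eqref{orp}.
\end{proof}

\subsection{Irregular lines}
Identify $(\theta,p)\in[-2,2)^2$ with the line $\{y:y\cdot e_{\theta+\pi/2}=p\}$, and put
\[X_r(\ell)=\int K_r(\dist(y,\ell))\,d\nu(y).\]
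For a dyadic square $L$ in this parameter space, of side $r\in[\de/100,1]$, let
\[\Omega(L)=\sup\{|X_t(\ell)-X_{t'}(\ell)|:t,t'\in[r,2r],\ \ell\in100L\}.\]
We write $r=R^{-v}$, and we set $g(v)=g(1)$ for $v>1$.

\begin{lemma}\label{xray}
The sum of $r^2\Omega(L)^2$ over the squares of side $r$ is $\lessapprox R^{-g(v)}$.
\end{lemma}
\begin{proof}
The function $t\partial_tX_t$ has the same form as $X_t$, with $K$ replaced by a smooth compactly supported kernel of integral zero. Apply $(r\partial_\theta)^i(r\partial_p)^j$ to it, with $i+j\le2$ and $t\in[r,2r]$. The result is a sum, with bounded coefficients, of terms
\[\int k_t(y\cdot e_{\theta+\pi/2}-p)\,q(y)\,d\nu(y),\]
where $q$ is a monomial and $k$ is again such a kernel. By Plancherel's theorem in $p$, the squared $L^2(d\theta\,dp)$ norm of each term is
\[\lesssim\int|\widehat{q\nu}(\xi)|^2\frac{|\widehat k(t|\xi|)|^2}{|\xi|}\,d\xi\lesssim r\int\frac{|\widehat{q\nu}(\xi)|^2}{(1+r^2|\xi|^2)^5}\,d\xi\lesssim r^{-1}\sup_y\nu(B(y,r)).\]
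This is $\lessapprox R^{-g(v)}$. Apply the Sobolev inequality on each $100L$, and integrate in $dt/t$.
\end{proof}

Fix a dyadic number $r_1\sim R^{-4\ka/a}$. A square $L$ of side $r$ is \emph{bad} if either $r\le r_1$ and $\Omega(L)>R^{-\ka}$, or $r>r_1$ and $\Omega(L)>R^\ka$.

Let $L$ be a maximal bad square, and let $S(L)$ be the set of $y\in[0,1]^2$ within $4r$ of some line of $L$. No ancestor of $L$ is bad, so telescoping gives $X_r\lessapprox R^\ka+\Omega(L)$ on $100L$. Hence $\nu(S(L))\lessapprox r(R^\ka+\Omega(L))$.

Let $B_y^r$ be the union of the $C_1r$-neighbourhoods of the $\theta$-projections of all maximal bad squares $L$ of side $r$ with $y\in S(L)$. Here $C_1$ is a large absolute constant. Lemma \ref{xray} and \eqref{floor} give
\begin{equation}\label{Br}
\int|B_y^r|\,d\nu(y)\lessapprox\begin{cases}R^{3\ka-g(v)}\lessapprox R^{-\ka},&r\le r_1,\\ R^{-\ka},&r>r_1.\end{cases}
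\end{equation}

\subsection{Bisectors}
Let $\ell$ be the perpendicular bisector of $x\ne x'$, and let $h=|x-x'|$. Then
\begin{equation}\label{bis}
|d_y(x)-d_y(x')|=2h\dist(y,\ell).
\end{equation}
Suppose that $|d_y(x)-d_y(x')|\le2\de$ and $h\ge C_0\de$, where $C_0$ is a large absolute constant. Write $\theta=\theta(x,y)$ and $\theta'=\theta(x',y)$, and let $\theta_\ell$ be the direction of $\ell$. Then
\begin{equation}\label{angle}
\dist(y,\ell)\le\de/h,\qquad|\theta-\theta'|\sim h,\qquad\theta_\ell=\tfrac12(\theta+\theta')+O(\de/h).
\end{equation}
Indeed, moving $x'$ radially by $O(\de)$ puts it on the circle about $y$ through $x$. This rotates the bisector by $O(\de/h)$, and afterwards the last formula is exact.

The pair $(x,x')$ is \emph{irregular} if $h\ge C_0\de$ and $\ell$ lies in a bad square of side at least $\de/(4h)$. Otherwise it is \emph{regular}. For a regular pair with $h\ge C_0\de$, telescoping gives
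\begin{equation}\label{reg}
\begin{aligned}
X_t(\ell)&\lessapprox R^\ka&&\text{for }t\ge\de/(2h),\\
|X_t(\ell)-X_{t'}(\ell)|&\lessapprox R^{-\ka}&&\text{for }t,t'\in[\de/(2h),r_1].
\end{aligned}
\end{equation}

\subsection{The good set}
Fix $s\in[b,1]$ and put
\[\rho=R^{-s},\qquad w=\de/\rho,\qquad\lambda=1-2s-3a+b,\qquad r_*=\tfrac1{100}R^{-\max\{s,1-2b\}}.\]
Since $s\ge b\ge a$, we have $\lambda\le1-3a-s\le1-4a$. Partition the angles into intervals $J$ of length $\rho$, and let $J^*$ be the $30\rho$-neighbourhood of $J$. Define
\[B_{y,J}=J^*\cap\bigcup_{w/100\le r<r_*}B_y^r.\]
This set is empty if $s\ge\frac12$.

Let $G$ be the set of pairs $(x,y)$ with the following properties, where $J$ is the interval containing $\theta=\theta(x,y)$.
\begin{enumerate}[label=(G\arabic*)]
\item $J^*\cap B_y^r=\emptyset$ for all $r\ge r_*$.
\item $B_{y,J}$ is covered by at most $R^{\lambda+4\ka}$ intervals of length $w$.
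\item $\theta\notin B_{y,J}+B_{y,J}-B_{y,J}$.
\item If $s<\frac12$, the bounds of Lemma \ref{rect} hold, with $\ka'=\ka$ and a large absolute $C$, for three rectangles: the $\rho\times w$ rectangle at $x$ parallel to $x-y$, the $w\times\de$ rectangle at $x$ perpendicular to $x-y$, and the $(w/\rho)\times w$ rectangle at $y$ parallel to $x-y$.
\end{enumerate}

\begin{lemma}\label{badsmall}
$(\mu\times\nu)(G^c)\lesssim R^{-c\ka}$.
\end{lemma}
\begin{proof}
Lemma \ref{rect} handles (G4). By \eqref{orp}, it suffices to show that each of the other conditions fails on a set of $(y,\theta)$ of measure $\lessapprox R^{-\ka}$.

The set $B_y^r$ is a union of intervals of length at least $r$. So its $31\rho$-neighbourhood has measure $\lesssim(1+\rho/r)|B_y^r|$. When $r\gtrsim\rho$, \eqref{Br} gives the bound needed for (G1). When $s<v\le1-2b$, we are in the second case of \eqref{alt}, and \eqref{stuck} gives
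\[(\rho/r)R^{3\ka-g(v)}\le R^{1-3a-b-s+3\ka}\le R^{1-5a+3\ka}\le R^{-\ka}.\]

For (G2) and (G3) we may assume $s<\frac12$. The scales in the definition of $B_{y,J}$ satisfy $R^{-g(v)}\lesssim R^{b-3a}$, by \eqref{stuck}. By \eqref{Br}, the number of $w$-intervals needed to cover $B_{y,J}$ therefore has average $\lessapprox(\rho/w)R^{3\ka+b-3a}=R^{\lambda+3\ka}$ over $y$ and $J$. Markov's inequality gives (G2).

When (G2) holds, the proportion of $J$ on which (G3) fails is $\lesssim(w/\rho)R^{3\lambda+12\ka}$. Finally,
\[3\lambda-(1-2s)=2-9a-4s+3b\le2-10a<0.\qedhere\]
\end{proof}

\section{Estimates for the good part}\label{good}
Put $\mu_y=\mu|_{G_y}$. For $\sigma\in[s,1]$, a \emph{$\sigma$-cell} of the pin $y$ is a set
\[\Gamma=\{x\in\supp\mu:d_y(x)\in[i\de,(i+2)\de],\ \theta(x,y)\in[10jR^{-\sigma},10(j+2)R^{-\sigma}]\},\]
with $i,j\in\Z$. These cells have bounded overlap and diameter at most $20R^{-\sigma}$. Define
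\[\cT(\sigma)=\de^{-1}\int\sum_\Gamma\mu_y(\Gamma)^2\,d\nu(y).\]
Using $2\mu_y(\Gamma)\mu_y(\Gamma')\le\mu_y(\Gamma)^2+\mu_y(\Gamma')^2$ for nearby cells, we get, for any fixed $C$,
\begin{equation}\label{compare}
\de^{-1}\int(\mu_y\times\mu_y)\{|x-x'|\le CR^{-\sigma},\ |d_y(x)-d_y(x')|\le C\de\}\,d\nu(y)\lesssim\cT(\sigma).
\end{equation}

Suppose that a cell $\Gamma$ contains a point $x\in G_y$, with $\theta(x,y)\in J$. The bisector of an irregular pair in $\Gamma$ lies in a maximal bad square $L$ of side $r\ge\de/(4h)\ge w/100$. By \eqref{angle}, $y\in S(L)$, and the half-sum of the two angles lies in $B_y^r\cap J^*$. In view of (G1),
\begin{equation}\label{half}
\text{the half-sum of the angles of any irregular pair in }\Gamma\text{ lies in }B_{y,J}.
\end{equation}

\subsection{Triangles}
\begin{proposition}\label{triangles}
No three points of $\Gamma\cap G_y$ are pairwise irregular. Consequently
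\[\cT(\sigma)\lessapprox R^{\ka-\min_{[\sigma,1]}f}\qquad(s\le\sigma\le1).\]
\end{proposition}
\begin{proof}
Three such points would contradict (G3), by \eqref{half} and the identity
\[\theta=\frac{\theta+\theta'}2+\frac{\theta+\theta''}2-\frac{\theta'+\theta''}2.\]
So every triple in $\Gamma\cap G_y$ contains a regular pair. Hence $\mu_y(\Gamma)^2$ is at most three times the $\mu_y\times\mu_y$ measure of the regular pairs in $\Gamma$. By \eqref{bis} and \eqref{reg}, a regular pair satisfies
\[\nu\{y:|d_y(x)-d_y(x')|\le2\de\}\lessapprox\frac{R^\ka\de}{|x-x'|+\de}.\]
Now use Fubini's theorem and \eqref{energy}.
\end{proof}

\subsection{Trapezoids}
Summing over $s$-cells, define
\[\cI=\de^{-1}\int\sum_\Gamma(\mu_y\times\mu_y)\{\text{irregular pairs in }\Gamma\}\,d\nu(y).\]
By \eqref{half}, $\cI=0$ if $s\ge\frac12$.

\begin{proposition}\label{trapezoids}
Suppose that $a>\frac29$, $s<\frac12$ and $A:=\min_{[s,1]}f\ge a$. Then
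\[\cI^2\lessapprox\cT(s)\big(\cT(s+\zeta)+R^{-A-\zeta}\big).\]
\end{proposition}
\begin{proof}
In this proof, $\preceq$ denotes an inequality up to a factor $O^*(R^{C\zeta})$, with $C$ absolute. We may assume $\cI>0$. Then \eqref{half} and (G2) force $\lambda+4\ka\ge0$, so that
\begin{equation}\label{third}
s\le1-3a+4\ka<\tfrac13-\zeta.
\end{equation}

\textbf{Step 1. Paths of length two.} Call $x,x''\in\Gamma\cap G_y$ \emph{linked} if some $x'\in\Gamma\cap G_y$ forms an irregular pair with each of them. Let $i(\Gamma)$ and $l(\Gamma)$ be the $\mu_y\times\mu_y$ measures of the irregular pairs and of the linked pairs in $\Gamma$. Cauchy--Schwarz in $x'$ gives $i(\Gamma)^2\le\mu_y(\Gamma)^2\,l(\Gamma)$. A second application gives
\[\cI^2\le\cT(s)\cdot\de^{-1}\int\sum_\Gamma l(\Gamma)\,d\nu(y).\]
By \eqref{compare}, the linked pairs with $|x-x''|<\rho R^{-\zeta}$ contribute $O(\cT(s+\zeta))$ to the last factor. Let $\mathcal F$ be the contribution of the other linked pairs. We must show that $\mathcal F\lessapprox R^{-A-\zeta}$.

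Partition the angles into intervals of length $w$. For a pin $y$, sort these pairs into \emph{classes} $Z$, according to the two intervals that contain $\theta(x,y)$ and $\theta(x'',y)$. Let $m(Z)$ be the $\mu_y\times\mu_y$ measure of the class, so that $\mathcal F\lesssim\de^{-1}\int\sum_Zm(Z)\,d\nu$. A linked pair is regular, by Proposition \ref{triangles}. By \eqref{half} it also satisfies
\begin{equation}\label{diff}
\tfrac12\big(\theta(x,y)-\theta(x'',y)\big)\in B_{y,J}-B_{y,J}.
\end{equation}
By (G2), each pin therefore has $\preceq w^{-1}R^{2\lambda}$ nonempty classes.

\textbf{Step 2. Nearby pairs.} Fix $(x,x'')\in Z$, and consider the pairs $(z,z'')\in Z$ with $|z-x|\le\rho$. The point $z$ lies in the first rectangle of (G4) at $x$, which has mass $\preceq wR^{-A}$. Fix $z$. Since $w^2\le\de$, all possible $z''$ lie in the second rectangle of (G4) centred at any one of them, which has mass $\preceq\de R^{-A}$. So these pairs have measure at most some $m_0\preceq w\de R^{-2A}$.

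Let $q(Z)$ be the measure of the quadruples $((x,x''),(z,z''))\in Z\times Z$ with $|x-z|>\rho$. Then $m(Z)^2\le m_0\,m(Z)+q(Z)$, and so
\[m(Z)\le m_0+q(Z)^{1/2}.\]
The terms $m_0$ contribute to $\mathcal F$ at most
\begin{equation}\label{near}
\de^{-1}w^{-1}R^{2\lambda}\cdot w\de R^{-2A}\le R^{-A}R^{2-9a},
\end{equation}
up to the factor allowed by $\preceq$. Here we used $\lambda\le1-4a$ and $A\ge a$.

\textbf{Step 3. A trapezoid localizes the pin.} Fix a quadruple with $|x-z|>\rho$. Let $Y$ be the set of pins for which $(x,x'')$ and $(z,z'')$ belong to a common class. We claim that
\begin{equation}\label{local}
\nu(Y)\preceq wR^{3s-3a-b}.
\end{equation}
Let $y\in Y$, and let $\ell$ be the bisector of $x,x''$. By \eqref{angle}, $y$ is within $wR^\zeta$ of $\ell$. Both $x$ and $z$ are within $O(w)$ of a line through $y$. So the line $xz$ has direction $\theta(x,y)+O(w/\rho)$ and passes within $O(w/\rho)$ of $y$. By \eqref{angle} and \eqref{third}, it makes an angle $\gtrsim\rho R^{-\zeta}$ with $\ell$.

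Thus $Y$ lies in a rectangle along $\ell$ of width $\preceq w$ and length $\preceq w/\rho^2$. Cover this by $\preceq R^s$ rectangles of size $(w/\rho)\times w$ parallel to $\ell$. If one of them contains $y\in Y$, then it lies in the third rectangle of (G4) at $y$, because $\theta_\ell=\theta(x,y)+O(\rho)$. By \eqref{stuck}, $g\ge3a+b-2s$ on $[1-2s,1-s]$. So this rectangle has mass $\preceq wR^{2s-3a-b}$, and \eqref{local} follows.

\textbf{Step 4. Summing over bisectors.} Assign to each nonempty class $Z$ of the pin $y$ the line through $y$ whose direction is the mean of the centres of its two intervals. Partition the space of lines into squares $L$ of side $wR^\zeta$. Write $Z\sim L$ if the assigned line lies in $L$. By \eqref{angle}, every pair in $Z$ then has its bisector in $CL$, for an absolute $C$. Let $\beta_L$ be the $\mu\times\mu$ measure of all pairs with $0<|x-x''|\le20\rho$ and bisector in $CL$. Then
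\[\sum_L\beta_L\lessapprox\rho R^{-A}.\]

Fix $L$. By \eqref{diff}, each pin has $\preceq R^{2\lambda}$ classes $Z\sim L$. If some pin has such a class, then $CL$ contains the bisector of a regular pair with $h\ge\rho R^{-\zeta}$. All pins with such a class lie within $O(wR^\zeta)$ of this line, so they have mass $\preceq w$ by \eqref{reg}. Fubini's theorem and \eqref{local} give
\[\int\sum_{Z\sim L}q(Z)\,d\nu\preceq wR^{3s-3a-b}\beta_L^2.\]
By Cauchy--Schwarz,
\[\int\sum_{Z\sim L}q(Z)^{1/2}\,d\nu\preceq wR^{(2\lambda+3s-3a-b)/2}\beta_L.\]
Now $2\lambda+3s-3a-b=2-9a-(s-b)\le2-9a$, and $w\rho=\de$. Summing over $L$ and adding \eqref{near}, we obtain $\mathcal F\preceq R^{-A-(9a-2)/2}$. This suffices when $\zeta$ is small.
\end{proof}

\section{Proof of Proposition \ref{reduced}}\label{proof}
For a Borel set $G'$ of pairs, define
\[\cN(t,G')=\int\sum_{Q\in\cD_t}\ \sup_{|z-y|\le R^{t-1}}\|u(\mu|_{Q\cap G'_y},z)\|_2^2\,d\nu(y).\]
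The following estimate is proved in Section \ref{inflation}.

\begin{proposition}[Ball inflation]\label{ball}
Let $t<t'$ be a step of cost $k$. For every $G'$ there is a set $G''$ with
\[(\mu\times\nu)((G'')^c)\lesssim(\mu\times\nu)((G')^c)+R^{-c\e},\qquad\cN(t,G'')\lessapprox R^k\cN(t',G')+R^{-10}.\]
\end{proposition}

\subsection{Case 1: $f\ge a+\ga$ on $[b,1]$}
Construct $G$ with $s=b$. If $x,x'\in Q\in\cD_b$, then moving the pin by $R^{b-1}$ changes $d_y(x)-d_y(x')$ by $O(\de)$. Since $\psi$ has compact support, \eqref{compare} and Proposition \ref{triangles} give
\[\cN(b,G)\lesssim\cT(b)\lessapprox R^{\ka-a-\ga}.\]
Apply Proposition \ref{ball} backwards along the chain of Lemma \ref{chain}. We obtain a set $G_0$, with complement of measure $\lesssim R^{-c\e}$, such that $\cN(s_0,G_0)\lessapprox R^{\ka-\ga}$. There are $O(R^{2s_0})$ squares in $\cD_{s_0}$, and each contributes a function supported on an interval of length $O(R^{-s_0})$. By Cauchy--Schwarz,
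\[\int\|u(\mu,y)\|_1\,d\nu\lesssim R^{-c\e}+\big(R^{s_0}\cN(s_0,G_0)\big)^{1/2}\lesssim R^{-c\e}.\]
This proves both (i) and (ii) in Case 1.

\subsection{Case 2: $f<a+\ga$ somewhere on $[b,1]$}
Let $s_1$ be the last point with $f(s_1)=a+\ga$, and let $s$ minimize $f(t)-\ga t$ on $[s_1,1]$. With $A=f(s)$, we have $a+\ga\le A\le a+2\ga$. By \eqref{floor} and the choice of $s$,
\begin{equation}\label{slope}
b\le s\le1-2\ga,\qquad f(t)\ge A+\ga(t-s)\quad(s\le t\le1).
\end{equation}
Construct $G$ for this $s$. Below, $Q$ ranges over the $O^*(R^A/\rho)$ squares of $\cD_s$ with positive mass.

For (ii), note that $u_Q=u(\mu|_{Q\cap G_y},y)$ is supported on an interval of length $O(\rho)$. On that interval $\int|\chi|^2\lesssim\rho R^{-\tau}$. Hence
\[\int\sup_\chi\Big|\int\chi\sum_Qu_Q\Big|\,d\nu\lessapprox\big(R^{A-\tau}\cT(s)\big)^{1/2}\lessapprox R^{(\ka-\tau)/2}.\]
Together with Lemma \ref{badsmall}, this proves (ii) if $\ka<\tau/2$.

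We turn to (i). Propositions \ref{triangles} and \ref{trapezoids} and \eqref{slope} give
\begin{equation}\label{errors}
\cI+\cT(s+\zeta)\lessapprox R^{-A+\ka-\ga\zeta/2}\le R^{-A-\ka}.
\end{equation}
Shrink $G$ by also requiring $\dist(\theta(x,y),r_1\Z)\ge r_1^2$. By \eqref{orp}, Lemma \ref{badsmall} remains true, and \eqref{errors} is preserved. Put
\[n_{Q,y}=\phi_\de*(d_y)_*(\mu|_{Q\cap G_y}).\]
We will compare $n_{Q,y}$ with a function that is smooth at the much larger scale $\bar\de=\rho R^{-\eta}$.

\textbf{Step 1. The comparison function.} Fix $Q$ and a point $x_Q\in Q\cap\supp\mu$. Put $m=\mu|_Q$, $L_y=|x_Q-y|$ and $\theta_y=\theta(x_Q,y)$. Define
\begin{align*}
p_\theta(t)&=\int K_{\bar\de}(t-(x-x_Q)\cdot e_\theta)\,dm(x),&
U(\theta)&=\iint K_{\bar\de}((x-x')\cdot e_\theta)\,dm\,dm,\\
\bar n_{Q,y}(t)&=\frac1{2L_y}\,p_{\theta_y}\Big(\frac{t-L_y^2}{2L_y}\Big),&
V(\theta)&=\iint K_\de((x-x')\cdot e_\theta)\,dm\,dm.
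\end{align*}
Since $\mu(Q)\lessapprox\rho R^{-A}$,
\begin{equation}\label{smooth}
p_\theta+\bar\de|p_\theta'|\lessapprox R^{\eta-A},\qquad U+|U'|\lessapprox\mu(Q)R^{2\eta-A}.
\end{equation}
Because $0\le\widehat K\le1$, we have $\|\bar n_{Q,y}\|_2^2\le U(\theta_y)/(2L_y)$. Also
\[d_y(x)=L_y^2+2L_y(x-x_Q)\cdot e_{\theta_y}+O(\rho^2)\qquad(x\in Q).\]
So \eqref{smooth} shows that $\langle n_{Q,y},\bar n_{Q,y}\rangle$ equals $U(\theta_y)/(2L_y)$, up to the error term displayed below. Expanding the square gives
\begin{equation}\label{pyth}
\|n_{Q,y}-\bar n_{Q,y}\|_2^2\le\|n_{Q,y}\|_2^2-\frac{U(\theta_y)}{2L_y}+O^*\Big(R^{2\eta-A}\big(\mu(Q\setminus G_y)+(\rho+w)\mu(Q)\big)\Big).
\end{equation}

We also need the bound
\begin{equation}\label{marstrand}
\int_{-1}^1|V-U|\,d\theta\lessapprox\mu(Q)R^{-A-\ga\eta}.
\end{equation}
By Plancherel's theorem, the left side is at most a constant times
\[\int_{\R^2}|\widehat m(\xi)|^2\min\{\bar\de|\xi|,\,1,\,(\de|\xi|)^{-10}\}\,\frac{d\xi}{|\xi|}.\]
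Without the minimum, the shell $|\xi|\sim R^t$ contributes $\lesssim\mu(Q)R^t\sup_xm(B(x,R^{-t}))$. By \eqref{slope}, this is $O^*(\mu(Q)R^{-A})$ times
\[R^{t-s}\quad(t\le s),\qquad R^{-\ga(t-s)}\quad(s\le t\le1),\qquad R^{t-1-\ga(1-s)}\quad(t\ge1).\]
Summing over the shells gives \eqref{marstrand}.

\textbf{Step 2. Light directions.} Call an interval $[jr_1,(j+1)r_1)$ \emph{light} if
\[\nu\{y:|\theta_y-jr_1|\le100r_1\}\le R^{\ga\eta/2}r_1.\]
Let $W$ be the union of the light intervals in $[-1,1]$. Put
\[W^\circ=\{\theta\in W:\dist(\theta,r_1\Z)\ge r_1^2/2\},\qquad Y_Q=\{y:\theta_y\in W\}.\]
If $x\in Q$ and $y\notin Y_Q$, then the pins $y'$ with $|\theta(x,y')-\theta(x,y)|\le200r_1$ have mass greater than $R^{\ga\eta/2}r_1$. Markov's inequality and \eqref{orp} give
\begin{equation}\label{heavy}
\sum_Q\mu(Q)\,\nu(Y_Q^c)\lesssim R^{-c\eta}.
\end{equation}

\textbf{Step 3. The second moment.} We have
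\[\int_{Y_Q}\|n_{Q,y}\|_2^2\,d\nu=\int_{Y_Q}\iint_{(Q\cap G_y)^2}K_\de(d_y(x)-d_y(x'))\,d\mu\,d\mu\,d\nu(y).\]
After summing over $Q$, the irregular pairs and the pairs with $h<\rho R^{-\zeta}$ are controlled by \eqref{errors}.

Consider any other pair $(x,x')$ that contributes, and let $\ell$ be its bisector. Then $\de/h\le R^{-\ga}$. By \eqref{angle}, the interval $I=[\theta_\ell-2\de/h,\theta_\ell+2\de/h]$ lies in $W^\circ$. Discarding the restrictions on $y$ and using \eqref{bis}, we bound the integral in $y$ by
\[\frac1{2h}X_{\de/(2h)}(\ell).\]
Put $r_2=r_1^3$, and let $\omega(\theta)$ be the value of $X_{r_2}$ on the line through $x_Q$ with direction $\theta$. By \eqref{reg}, $X_{\de/(2h)}(\ell)$ is within $O^*(R^{-\ka})$ of both $X_{r_1}(\ell)$ and $X_{r_2}(\ell)$. The first is $\lesssim R^{\ga\eta/2}$, by lightness. The second is $\omega(\theta)+O(R^{-\ka})$ for all $\theta\in I$, since $X_{r_2}$ is $O(r_2^{-2})$-Lipschitz and $\ell$ meets $Q$.

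Let $\tilde\omega=\min\{\omega,CR^{\ga\eta/2}\}$, with $C$ large. Since $\int_IK_\de((x-x')\cdot e_\theta)\,d\theta\ge1/h$, we obtain
\[\frac1{2h}X_{\de/(2h)}(\ell)\le\frac12\int_{W^\circ}K_\de((x-x')\cdot e_\theta)\,\tilde\omega(\theta)\,d\theta+O^*\Big(\frac{R^{-\ka}}h\Big).\]
Integrate over these pairs. By \eqref{energy}, the error terms sum over $Q$ to $O^*(R^{-A-\ka})$. By \eqref{marstrand}, the main term is at most
\[\frac12\int_{W^\circ}\tilde\omega V\,d\theta\le\frac12\int_{W^\circ}\omega U\,d\theta+O^*\big(\mu(Q)R^{-A-\ga\eta/2}\big).\]
Finally, $\omega(\theta)=\int K_{r_2}(L_y\sin(\theta-\theta_y))\,d\nu(y)$, and for $\theta\in W^\circ$ only pins in $Y_Q$ contribute. Fubini's theorem and \eqref{smooth} give
\[\frac12\int_{W^\circ}\omega U\,d\theta\le\int_{Y_Q}\frac{U(\theta_y)}{2L_y}\,d\nu(y)+O^*\big(r_2\,\mu(Q)R^{2\eta-A}\big).\]

\textbf{Step 4. Conclusion.} The last main term cancels the negative term in \eqref{pyth}. By Lemma \ref{badsmall} and $\eta\ll\ka$,
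\[\sum_Q\int_{Y_Q}\|n_{Q,y}-\bar n_{Q,y}\|_2^2\,d\nu\lessapprox R^{-A-\ga\eta/2}.\]
Each of these functions is supported on an interval of length $O(\rho)$. So Cauchy--Schwarz yields
\[\sum_Q\int_{Y_Q}\|n_{Q,y}-\bar n_{Q,y}\|_1\,d\nu\lessapprox R^{-\ga\eta/4}.\]
Now $u(\mu|_{Q\cap G_y},y)$ is an $N$-th difference of $n_{Q,y}$ with step $\de$. Its $L^1$ norm is therefore
\[\lesssim\|n_{Q,y}-\bar n_{Q,y}\|_1+\mu(Q)\,\de/\bar\de.\]
Since $\de/\bar\de\le R^{-\ga}$, Lemma \ref{badsmall} and \eqref{heavy} now give $\int\|u(\mu,y)\|_1\,d\nu\lesssim R^{-c\eta}$. This completes the proof of Proposition \ref{reduced}.\qed

\section{The ball inflation estimate}\label{inflation}
\begin{proof}[Proof of Proposition \ref{ball}]
Put $\rho=R^{-t}$, $w=R^{t-1}$, $l=R^{t'-1}$ and $H_0=\min_{[t,t']}H$. The definition of a step gives
\[w\le R^{-\e}l,\qquad w\le\rho\le w/l,\qquad R\rho^2\le1/l.\]

\textbf{Step 1. The new good set.} Tile the plane by squares $P$ of side $l/10$. Pins in squares of very small mass form a set of mass $\lesssim R^{-\e}$. After discarding them, we may assume $\nu(P)\gtrapprox lR^{-H(t')}$.

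Use Markov's inequality to choose $y_P\in P$ at which both $\mu((G'_y)^c)$ and the integrand of $\cN(t',G')$ are at most three times their $\nu$-averages over $P$. For each $Q\in\cD_t$ of positive mass, fix $x_Q\in Q\cap\supp\mu$. Let $T_{Q,y}$ be the $(l/10)\times4w$ rectangle centred at $y$ and pointing towards $x_Q$.

Call $(Q,y)$ \emph{light} if $\nu(CT_{Q,y})\le R^{C'\e}wR^{-H_0}$. Here $C$ is a large absolute constant, and $C'$ is chosen according to Lemma \ref{rect} with $\ka'=\e$. For $x\in Q$, the directions $\theta(x,y)$ and $\theta(x_Q,y)$ differ by $O(\rho)=O(w/l)$. So that lemma shows that $(Q,y)$ is light outside a set of pairs $(x,y)$ of measure $\lesssim R^{-c\e}$.

For $y\in P$, let $G''_y$ be the union of the sets $Q\cap G'_{y_P}$ over all $Q$ with $(Q,y)$ light. The bound for the complement of $G''$ follows.

\textbf{Step 2. Local constancy.} Fix $P$ and $Q$, and put $m=\mu|_{Q\cap G'_{y_P}}$. Let $\Psi=\psi*\psi(-\,\cdot)$, and consider the nonnegative function
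\[F(z)=\|u(m,z)\|_2^2=\iint\Psi_\de(d_z(x)-d_z(x'))\,dm\,dm.\]
Let $e$ be the long direction of $T_{Q,y}$, and let $z\in T_{Q,y}$. The pairs in the support of the integrand satisfy $|(x-x')\cdot(x+x'-2z)|\lesssim\de$. The vector $x+x'-2z$ has direction within $O(\rho)$ of $e$, so $|(x-x')\cdot e|\lesssim\rho^2$. Consequently
\[|\partial_e^i\partial_{e^\perp}^jF|\lesssim R\,(R\rho^2)^i(R\rho)^j\le R\,l^{-i}w^{-j}\quad\text{on }T_{Q,y}.\]
Convolve $F$ with a bump of integral $1$, adapted to an $R^{-\e}l\times R^{-\e}w$ rectangle, whose moments of orders $1,\dots,N-1$ vanish. Taylor's theorem and $F\ge0$ give
\[\sup_{|z-y|\le w}F(z)\lessapprox\frac1{wl}\int_{T_{Q,y}}F+R^{-50}.\]

If $T_{Q,y}$ meets $T_{Q,y'}$, then $y'\in CT_{Q,y}$. So the light pins whose rectangles contain a given point have mass $\lessapprox wR^{-H_0}$. Let $\chi_P\ge0$ be a smooth bump at scale $l$, equal to $1$ on $B(y_P,l/2)$ and supported in $B(y_P,l)$. Integrating over the light pins in $P$, we get
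\begin{equation}\label{avg}
\int_{\{y\in P:\,(Q,y)\text{ light}\}}\ \sup_{|z-y|\le w}F(z)\,d\nu(y)\lessapprox\nu(P)\Big(R^{H(t')-H_0}\,l^{-2}\!\int F\chi_P+R^{-50}\Big).
\end{equation}

\textbf{Step 3. Orthogonality.} Split $m$ among the squares $Q'\in\cD_{t'}$ contained in $Q$. The function $z\mapsto d_z(x)-d_z(x')$ is affine, with gradient of length $2|x-x'|$. If $|x-x'|\ge R^\e\de/l=R^{\e-t'}$, then the vanishing moments of $\Psi$ give
\[l^{-2}\int\Psi_\de(d_z(x)-d_z(x'))\,\chi_P(z)\,dz=O(R^{-50}).\]
Each $Q'$ is within $R^{\e-t'}$ of only $O(R^{2\e})$ squares of $\cD_{t'}$. By Cauchy--Schwarz,
\[l^{-2}\int F\chi_P\lessapprox\sum_{Q'\subset Q}\ \sup_{|z-y_P|\le l}\|u(\mu|_{Q'\cap G'_{y_P}},z)\|_2^2+R^{-50}.\]
Insert this into \eqref{avg}, and sum over $Q$ and $P$. By the choice of the points $y_P$, we obtain $\cN(t,G'')\lessapprox R^{H(t')-H_0}\cN(t',G')+R^{-10}$, as required.
\end{proof}

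\begin{thebibliography}{99}
\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.
\bibitem{Fal} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika 32 (1985), 206--212.
\bibitem{FS} J. B. Fiedler and D. M. Stull, \emph{Dimension of pinned distance sets for semi-regular sets}, preprint, 2023.
\bibitem{GLW} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.
\bibitem{ILL} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.
\bibitem{IY} A. Iosevich and A. Yavicoli, \emph{Improved dimension bounds for Falconer's distance problem in the plane}, arXiv:2610.05500.
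\bibitem{Kau} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.
\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.
\bibitem{Liu19} B. Liu, \emph{An $L^2$-identity and pinned distance problem}, Geom. Funct. Anal. 29 (2019), 283--294.
\bibitem{Liu26} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata-Takeuchi-type estimates}, arXiv:2603.15328.
\bibitem{LSZ} B. Lund, A. Sheffer and F. de Zeeuw, \emph{Bisector energy and few distinct distances}, Discrete Comput. Geom. 56 (2016), 337--356.
\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026, github.com/openai/math.
\bibitem{Orp} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019), 1273--1294.
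\bibitem{ST} J. Solymosi and Cs. D. T\'oth, \emph{Distinct distances in the plane}, Discrete Comput. Geom. 25 (2001), 629--634.
\bibitem{Sze} L. A. Sz\'ekely, \emph{Crossing numbers and hard Erd\H os problems in discrete geometry}, Combin. Probab. Comput. 6 (1997), 353--358.
\bibitem{Wang} Q. Wang, \emph{Regularity of distance measures for positively curved norms above the Falconer threshold}, arXiv:2612.48827.
\bibitem{Wol} T. Wolff, \emph{Decay of circular means of Fourier transforms of measures}, Int. Math. Res. Not. (1999), no.~10, 547--567.
\end{thebibliography}

\end{document}
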